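# Eigenvarieties of holomorphic cusp forms for every Shimura variety and every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct equidimensional eigenvarieties of overconvergent holomorphic cusp forms, with Zariski dense classical points, for an arbitrary Shimura datum and an arbitrary prime $p$. This includes the exceptional Shimura varieties and groups that are not quasi-split at $p$. The main tool is a Kawamata–Viehweg vanishing theorem for non-proper rigid spaces.

## 1. Introduction

### 1.1. Previous results

Andreatta–Iovita–Pilloni [AIP] constructed eigenvarieties of overconvergent Siegel cusp forms. Brasca [Br] treated PEL data with non-empty ordinary locus. Hernandez [Her] treated PEL data of types A and C at all unramified primes.

The most general result I know is due to Boxer–Pilloni [BP]. They construct coherent eigenvarieties, in all cohomological degrees, under two hypotheses: the datum is **of abelian type**, and $G_{\mathbb Q_p}$ is **quasi-split**. Their vanishing theorems come from the affineness of the Hodge–Tate period map on the perfectoid Shimura variety. For exceptional Shimura varieties, perfectoidness is known pointwise [He], and globally in the compact case for large $p$ [Pa].

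There are also eigenvarieties built from Betti cohomology [Ur, BSW], and parabolic eigenvarieties for groups compact at infinity [Lo]. These do not provide families of holomorphic forms, and their classicality theorems concern cohomological weights only.

We remove both hypotheses of [BP] for holomorphic cusp forms, which is the setting of the main theorem of [Her].

### 1.2. Statement

Let $(G,\mathbb X)$ be a Shimura datum, $p$ a prime and $C=\mathbb C_p$. Fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $C$. Let $G^c$ be the usual central quotient of $G$ through which automorphic coefficients factor [DLLZ, §5]. A superscript $c$ denotes the image in $G^c$.

Let $Q=LN$ be any parabolic subgroup of $G_{\mathbb Q_p}$, for example a minimal one. Choose a maximal torus and a Borel subgroup $T\subset B\subset Q$ over $\overline{\mathbb Q}_p$, with $T\subset L$. Let $\Delta_L\subset\Delta$ be the simple roots of $L$ and $G$.

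Let $P\supset B$ be the parabolic for which $G/P$ is the target of the Hodge–Tate period map, and let $M$ be its Levi factor. The roots of $M$ are called compact. Let $2\rho_c$ and $2\rho_n$ be the sums of the compact and of the noncompact positive roots, and put $\delta=2\rho_n-2\rho_c$.

Weights of holomorphic forms are elements of $X^*(T^c)$, normalized as in §3. An elliptic modular form of weight $k$ has $\langle\lambda,\alpha^\vee\rangle=k$. Fix $\lambda_0\in X^*(T^c)$ such that, for all $\alpha\in\Delta_L$,

$$\langle\lambda_0,\alpha^\vee\rangle\ge0,\qquad\text{and}\qquad \langle\lambda_0-\delta,\alpha^\vee\rangle>0\ \text{ if $\alpha$ is noncompact}.\tag{R}$$

If $Q$ is a Borel subgroup, (R) is empty and one can take $\lambda_0=0$.

Let $A$ be the maximal torus quotient of $L^c$, and $A_0$ the maximal compact subgroup of $A(\mathbb Q_p)$. Let $\mathcal W$ be the rigid space over $C$ of continuous characters of $A_0$. A point of $\mathcal W$ is *locally algebraic* if it equals $\chi\psi$, with $\chi\in X^*(A_C)$ and $\psi$ of finite order.

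Fix a neat tame level $K^p$ and a compact open subgroup $L_0\subset L(\mathbb Q_p)$. Let $Z_L$ be the maximal split central torus of $L$. Let $\Lambda^+\subset X_*(Z_L)$ be the monoid of cocharacters that are nonnegative on the roots in $N$, and fix $\nu_0\in\Lambda^+$ positive on these roots. Let $\mathbf T$ be the tensor product of $\mathbb Z[\Lambda^+]$ with a commutative subalgebra of the Hecke algebra of $K^p$, such as the unramified one. Write $U\in\mathbf T$ for the element given by $\nu_0$. Slopes are valuations of eigenvalues of $U$, with $v(p)=1$.

In §4 we define the $\mathbf T$-module $S^\dagger_\kappa$ of overconvergent, locally analytic cusp forms of weight $(\lambda_0,\kappa)$.

**Theorem A.** There are a rigid space $\mathcal E$ over $C$, a map $w:\mathcal E\to\mathcal W$ that is finite locally on the source, and a homomorphism $\mathbf T\to\mathcal O(\mathcal E)$ with the following properties.

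1. $\mathcal E$ is equidimensional of dimension $\dim\mathcal W$. The image of each irreducible component is Zariski open in a component of $\mathcal W$.
2. For every $\kappa\in\mathcal W(C)$, the points of $w^{-1}(\kappa)$ correspond bijectively to the finite slope eigensystems of $\mathbf T$ in $S_\kappa^\dagger$.
3. Let $\kappa=\chi\psi$ be locally algebraic, and put $\lambda=\lambda_0+\chi$. Classical cusp forms of weight $\lambda$ and nebentypus $\psi$ embed in $S^\dagger_\kappa$. So every classical finite slope eigenform gives a point of $\mathcal E$.
4. If moreover $\lambda$ is dominant and
$$h<b(\lambda):=\min_{\alpha\in\Delta\setminus\Delta_L}\langle\lambda,\alpha^\vee\rangle\langle\alpha,\nu_0\rangle,$$
then every form of slope $\le h$ in $S^\dagger_\kappa$ is classical.
5. Classical points are Zariski dense in $\mathcal E$, and accumulate at every point of locally algebraic weight.

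Here are two consequences outside the range of [Her] and [BP].

* Suppose $G_{\mathbb Q_p}$ is quasi-split and $Q$ is a Borel subgroup. On any Shimura variety, every finite slope holomorphic cuspidal eigenform lies in a family of dimension $\operatorname{rank}G^c$, even if its weight is irregular or its slope critical. This applies to types $E_6$, $E_7$ and all types D.
* Let $G=GU(a,b)$ over an imaginary quadratic field, with $a\ne b$ and $a+b$ even, and suppose $G_{\mathbb Q_p}$ is not quasi-split. For minimal $Q$, the set $\Delta_L$ consists of one compact root. So every finite slope holomorphic cuspidal eigenform lies in a family of dimension $a+b$.

The proof rests on the following theorem.

**Theorem B.** Let $E/\mathbb Q_p$ be finite. Let $\mathfrak X$ be an admissible formal $\mathcal O_E$-scheme with smooth generic fibre $X$ of pure dimension $n$. Suppose its special fibre $\mathfrak X_0$ is proper over an affine scheme of finite type. Let $\mathcal L,\mathcal H$ be line bundles on $\mathfrak X$ such that:

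* $\mathcal L|_{\mathfrak X_0}$ is globally generated, and $\mathcal H|_{\mathfrak X_0}$ is ample;
* for some $k\geq1$ there is $e\in H^0(X,\mathcal L^k\otimes\mathcal H^{-1})$ whose zero set is a simple normal crossings divisor, possibly empty.

Then $H^i(X,\Omega^n_X\otimes\mathcal L)=0$ for all $i>0$.

These hypotheses survive twisting $\mathcal L$ by a line bundle that is trivial modulo $p$. This is why the theorem applies to $p$-adic weights.

**Sources and scope.** The proof of Theorem B is inspired by Bhatt's $p$-adic approach to Kodaira vanishing through Frobenius and almost coherence [Bh]. The formal models in §3 follow an idea of Scholze [S3]. Overconvergent forms are defined through the period map, following [AIP, CHJ, BP]; we do not compare this with the canonical subgroup definition of [Her]. The classicality proof adapts Kassaei's gluing method [Ka]. We work over $\mathbb C_p$ and in degree zero, and do not claim that the bound in (4) is optimal.

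## 2. Proof of Theorem B

"Almost zero" means killed by the maximal ideal of $\mathcal O_C$. For $a\in\mathbb Q$, we write $p^a$ for an element of valuation $a$. We use two known results.

**(Z)** [Za, §§1.2–1.4] Let $\mathfrak Y$ be an admissible formal $\mathcal O_C$-scheme with generic fibre $Y$ of dimension $d$, and let $\tau:Y_{\text{ét}}\to\mathfrak Y_{\rm Zar}$ be the natural map. The sheaves $R^b\tau_*(\mathcal O^+/p)$ are almost coherent on $\mathfrak Y/p$, and are almost zero for $b>d$. For every $\eta>0$, an almost coherent sheaf receives a map from a finitely presented sheaf with kernel and cokernel killed by $p^\eta$.

**(S)** [S1, Cor. 6.13, Prop. 6.16] For smooth $Y/E$, the pro-étale sheaf $\widehat{\mathcal O}(n)$ is resolved by the graded de Rham complex, whose term in degree $j$ is $\operatorname{gr}^{n-j}\mathcal O\mathbb B_{\rm dR}\otimes\Omega^j_Y$. On a small affinoid $W\subset Y$:

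* $R\Gamma(W,\operatorname{gr}^i\mathcal O\mathbb B_{\rm dR})=0$ for $i\neq0$;
* $R\Gamma(W_C,\operatorname{gr}^i\mathcal O\mathbb B_{\rm dR})=\mathcal O(W_C)(i)$, in degree zero.

Scale $e$ so that it is integral. Let $\Theta=\bigcup\Theta_i$ be its zero set, put $\Theta_J=\bigcap_{i\in J}\Theta_i$, and let $j:X\setminus\Theta\to X$ be the inclusion. Write $j_!\mathcal G$ for the extension by zero of $\mathcal G|_{X\setminus\Theta}$. A superscript $+$ denotes the étale $\mathcal O^+$-lattice defined by a line bundle on $\mathfrak X$. Checking on stalks gives an exact sequence

$$0\to j_!\mathcal O^+/p^m\to\mathcal O^+_X/p^m\to\bigoplus_{|J|=1}\mathcal O^+_{\Theta_J}/p^m\to\bigoplus_{|J|=2}\mathcal O^+_{\Theta_J}/p^m\to\cdots.\tag{1}$$

**Step 1: Serre vanishing.** Let $\mathcal B$ be a line bundle on $\mathfrak X$ that is ample on $\mathfrak X_0$. We claim that for $m\gg0$,

$$p^{1/2}\,H^i\big(X_C,\,j_!(\mathcal B^m)^+/p\big)=0\qquad(i>n).\tag{2}$$

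Apply (Z) to $\mathfrak X$ and to the closures of the $\Theta_J$, which have generic dimension $n-|J|$. By (1), the sheaves $\mathcal R^b=R^b\tau_*(j_!\mathcal O^+/p)$ are almost coherent, and almost zero for $b>n$.

A finitely presented sheaf on $\mathfrak X\otimes\mathcal O_C/p$ descends to a finite extension of $E$. There it is a successive extension of coherent sheaves on the special fibre, so it satisfies Serre vanishing. By the approximation statement in (Z), for $m\gg0$ the element $p^{1/(2n+2)}$ kills $H^a(\mathcal R^b\otimes\mathcal B^m)$ whenever $a+b>n$. Only $0\le a\le n$ contributes, so the Leray spectral sequence gives (2).

**Step 2: a Nakayama argument.** Let $\mathcal G$ be a $p$-torsion-free étale sheaf of $\mathcal O_C$-modules on $X_C$. Let $\widehat H^i(\mathcal G)$ be the cohomology of $R\varprojlim_m R\Gamma(X_C,\mathcal G/p^m)$, and let $\varpi$ be a pseudo-uniformizer. Then

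$$\varpi^{1/2}H^i(X_C,\mathcal G/\varpi)=0\quad\Longrightarrow\quad\varpi^{1/2}\widehat H^i(\mathcal G)=0.\tag{3}$$

Indeed, $\widehat H^i(\mathcal G)/\varpi$ injects into $H^i(X_C,\mathcal G/\varpi)$. So $H'=\varpi^{1/2}\widehat H^i(\mathcal G)$ satisfies $H'=\varpi^{1/2}H'$. It is derived $p$-complete, being the image of an endomorphism of a derived complete module. Hence $H'=0$.

**Step 3: Frobenius.** Let $\epsilon=p^{-s}$ with $p^s\ge k$. In local integral trivializations, $e$ is a function $u\in\mathcal O^+$ that is invertible in $\mathcal O$ away from $\Theta$. On $(X\setminus\Theta)_{C,\text{ét}}$ put

$$\mathcal L^+_\epsilon=u^\epsilon\mathcal L^+.$$

The root $u^\epsilon$ exists étale locally, and this lattice does not depend on any choices.

The bundle $\mathcal B=\mathcal L^{p^s-k}\otimes\mathcal H$ is ample on $\mathfrak X_0$. Take $r\ge s$, and put $m=p^{r-s}$ and $\varpi=p^{1/p^r}$. The $p^r$-th power map $\mathcal O^+/\varpi\to\mathcal O^+/p$ is an isomorphism of étale sheaves, as one sees on geometric stalks. It induces a Frobenius-semilinear isomorphism

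$$\mathcal L_\epsilon^+/\varpi\ \xrightarrow{\ \sim\ }\ u^m(\mathcal L^{p^r})^+/p\ \cong\ (\mathcal B^m)^+/p$$

away from $\Theta$. The second identification is given by $e^m$.

By (2), for $r\gg0$ the element $\varpi^{1/2}$ kills $H^i(X_C,j_!\mathcal L_\epsilon^+/\varpi)$ for $i>n$. Apply (3) and let $r\to\infty$. We find that $\widehat H^i(j_!\mathcal L_\epsilon^+)$ is almost zero for $i>n$. By the long exact sequence, so is $H^i(X_C,j_!\mathcal L^+_\epsilon/p)$.

As $\epsilon\to0$ the lattices $\mathcal L_\epsilon^+$ increase. Their union is almost equal to $\mathcal L^+$, because $|u|$ is locally bounded below away from $\Theta$. Cohomology on the quasi-compact separated space $X_C$ commutes with filtered colimits. So $H^i(X_C,j_!\mathcal L^+/p)$ is almost zero for $i>n$, and (3) gives

$$\widehat H^i(j_!\mathcal L^+)[1/p]=0\qquad(i>n).\tag{4}$$

**Step 4: Hodge–Tate weights.** For $Y=X$, $X_C$ or $\Theta_J$, put

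$$R(Y)=R\Gamma(Y_{\text{proét}},\mathcal L\otimes\widehat{\mathcal O}(n))=\big(R\varprojlim_m R\Gamma(Y_{\text{ét}},\mathcal L^+/p^m(n))\big)[1/p].$$

For $J\neq\emptyset$, the $E$-space $\Theta_J$ has dimension $<n$, so (S) gives $R(\Theta_J)=0$. By (1), $R(X)$ does not change if we replace $\mathcal L^+$ by $j_!\mathcal L^+$. Hence $H^{n+i}R(X)\to H^{n+i}R(X_C)$ factors through $\widehat H^{n+i}(j_!\mathcal L^+)(n)[1/p]$. By (4), this map is zero for $i>0$.

Now include $\Omega^n_X$ in the last term of the resolution in (S). Over $C$, that resolution pushes forward to the complex with terms $\Omega^j_{X_C}(n-j)$. Its differentials are zero, since the graded connection is $\mathcal O$-linear and kills Tate twists of constants. Projecting to the last term, we obtain maps

$$H^i(X,\Omega^n\otimes\mathcal L)\to H^{n+i}R(X)\to H^{n+i}R(X_C)\to H^i(X_C,\Omega^n\otimes\mathcal L).$$

The composite is extension of scalars. It is injective, as one sees on Čech complexes, because $E$ is a topological direct summand of $C$. The middle map is zero for $i>0$. This proves Theorem B. ∎

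## 3. The flag space and its period map

We suppress $K^p$, and write $\mathrm{Sh}_K$ for $K\subset G(\mathbb Q_p)$ compact open. Choose a finite $E/\mathbb Q_p$ that contains the reflex field and over which $T$ is defined and split.

Fix a smooth projective toroidal compactification at some base level. At smaller levels, let $\overline{\mathrm{Sh}}_K$ be its normalization in $\mathrm{Sh}_K$. It carries the canonical extension of the automorphic $M^c$-torsor, compatibly with change of level and with refinement of cone decompositions [Ha].

Let $N_B$ be the unipotent radical of $B$. Dividing the torsor by $N_B\cap M$ and by $B\cap M$ gives

$$\overline Y_K\longrightarrow\overline F_K\longrightarrow\overline{\mathrm{Sh}}_K.$$

The first map is a $T^c$-torsor. The *flag space* $\overline F_K$ is projective of dimension $n=\dim G/B$. We omit the bars over the open Shimura variety, and use the subscript $\infty$ for the tower over all $K$.

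For $\lambda\in X^*(T^c)$, let $\omega^\lambda$ be the line bundle on $\overline F_K$ of functions on $\overline Y_K$ with $f(y\tau)=\lambda(\tau)f(y)$. Define $\mathcal O(\lambda)$ on $G/B$ in the same way from $G^c/N_B$. It is globally generated when $\lambda$ is dominant.

We use the following consequence of the logarithmic Riemann–Hilbert correspondence [DLLZ]. It holds for every Shimura datum.

**(HT)** [BP, §4.4.38 and Thm. 4.4.40], [RC, §4.2] Trivialize $\mathbb Z_p(1)$ over $C$. On the pro-Kummer-étale tower $\overline{\mathrm{Sh}}_\infty$, with its completed structure sheaf $\widehat{\mathcal O}$, there is a period map to $G/P$. The standard $M^c$-torsor on $G/P$ pulls back to the automorphic $M^c$-torsor. Over the open Shimura variety, these data are $G(\mathbb Q_p)$-equivariant and compatible with prime-to-$p$ Hecke operators.

Passing to quotients gives maps

$$\pi:\overline F_\infty\to G/B,\qquad\tilde\pi:\overline Y_\infty\to G^c/N_B,\qquad \pi^*\mathcal O(\lambda)=\omega^\lambda\otimes\widehat{\mathcal O}.$$

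They are continuous on underlying spaces, and $\tilde\pi$ is $T^c$-equivariant. We let $G(\mathbb Q_p)$ act on the left.

Write $\widetilde F_K\to\overline F_K$ for the flag space over a smooth projective refinement at level $K$, and $D$ for its reduced boundary. By Kodaira–Spencer, $\omega^{2\rho_n}$ is the pullback of the log canonical bundle of the compactified Shimura variety (see [RC] for the sign). That bundle is big [Mu, Prop. 3.4]. The relative canonical bundle of the flag space is $\omega^{-2\rho_c}$. Hence

$$\Omega^n_{\widetilde F_K}=\omega^\delta(-D).\tag{5}$$

The space of holomorphic cusp forms of weight $\lambda$ is $H^0(\widetilde F_{K,C},\omega^\lambda(-D))$.

**Lemma 1.** Let $f$ be a section of $\widehat{\mathcal O}$ near $x\in|\overline F_\infty|$, and let $c\ge1$. There are a level $K$, a finite $E'/E$, an affinoid $W\subset\overline F_{K,E'}$ and $g\in\mathcal O(W)$ such that $x$ lies over $W$ and $|f-g|\le|p|^c$ on the preimage of $W$.

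*Proof.* Let $k(x)$ be the union of the residue fields of $x$ at finite levels. The value of $f$ at a log geometric point over $x$ is Galois invariant. By Ax–Sen–Tate it lies in the completion of $k(x)$. Values of functions defined at finite level over finite extensions of $E$ are dense in that field, so we can achieve the inequality at $x$. The inequality defines an open set, and preimages of affinoids $W$ form a basis of the topology. ∎

**Lemma 2.** Let $Z$ be a union of connected components of some $\overline F_{K,C}$. Suppose $s_0,\dots,s_l\in H^0(G/B,\mathcal O(\lambda))$ have no common zero on $\pi(Z_\infty)$. For $K'$ small and $E'$ large, the following holds.

Let $X$ be a reduced projective $E'$-scheme mapping to $Z_{K'}$. Any flat projective model of $X$ has an admissible blow-up $\mathfrak X$ on which $\omega^\lambda$ extends to a line bundle whose restriction to $\mathfrak X_0$ is generated by sections $\bar s_0,\dots,\bar s_l$. The tube of $\{\bar s_0\neq0\}$ is the locus where $|s_i|\le|s_0|$ for all $i$.

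*Proof.* By Lemma 1 and quasi-compactness, there are a finite affinoid cover $(W_a)$ of some $Z_{K',E'}$ and sections $s_{i,a}\in\omega^\lambda(W_a)$ with

$$|s_i-s_{i,a}|\le|p|\max_j|s_j|$$

over $W_a$. The invertible $\mathcal O^+$-modules $\sum_i\mathcal O^+s_{i,a}$ agree on overlaps. The $s_{i,a}$ glue modulo $p$ to generating sections of the resulting lattice.

The ringed space $(X^{\rm an},\mathcal O^+)$ is the inverse limit of the admissible blow-ups of the given model. So the lattice and these sections descend to one of them. The description of the tube follows from the displayed inequality. ∎

**Lemma 3.** Let $Z$ be a connected component of $\overline F_{K,C}$.

1. $\omega^\lambda|_Z$ is nef if $\lambda$ is dominant, and big if $\lambda$ is strictly dominant.
2. $\pi(Z_\infty)$ meets every non-empty open subset of $(G/B)^{\rm an}$.

*Proof.* (1) Let $\lambda$ be dominant, and apply Lemma 2 to a basis of $H^0(\mathcal O(\lambda))$. On a finite cover of $Z$, the bundle $\omega^\lambda$ has a model that is nef on the special fibre. Degrees of curves are constant in flat families, so $\omega^\lambda$ is nef.

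The bundle $\omega^{2\rho_c+2\rho_n}$ is relatively ample over $\overline{\mathrm{Sh}}_K$, and $\omega^{2\rho_n}$ is pulled back from a big bundle. So $\omega^{\lambda_1}$ is big for $\lambda_1=2\rho_c+2a\rho_n$ with $a\gg0$. If $\lambda$ is strictly dominant, then $m\lambda-\lambda_1$ is dominant for $m\gg0$. Thus $\omega^{m\lambda}$ is a product of a big and a nef bundle, and is big.

(2) We may assume $n>0$. Choose $\mathcal O(\lambda)$ very ample, and $n$ sections with finite common zero set. An element of $G(C)$ moves this finite set into the given open set: move it into the big cell, contract it with the torus, and translate.

If $\pi(Z_\infty)$ misses the open set, Lemma 2 applies to the $n$ translated sections. On the special fibre, $\omega^\lambda$ is then pulled back from $\mathbb P^{n-1}$. So $(\omega^\lambda)^n=0$ on a finite cover of $Z$. This is impossible for a nef and big bundle. ∎

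## 4. Overconvergent forms

### 4.1. Levels and neighbourhoods

Choose a faithful representation $G_{\mathbb Q_p}\subset GL_d$. Take a basis of $Z_L$-eigenvectors, ordered by decreasing $\nu_0$-weight, such that $L_0\subset GL_d(\mathbb Z_p)$. The $\nu_0$-weights divide matrices into blocks. The big cell $\overline NLN$ of $G$ is the intersection of $G$ with the corresponding big cell of $GL_d$. Take $G(\mathbb Q_p)\cap GL_d(\mathbb Z_p)$ as the base level in §3. Put

$$\mathbb B_r=\{z\in\overline N^{\rm an}:z\equiv1\bmod p^r\},\qquad N_0=N(\mathbb Q_p)\cap GL_d(\mathbb Z_p),\qquad I_r=\mathbb B_r(\mathbb Q_p)L_0N_0.$$

For $r\gg0$, $I_r$ is a group. It consists of the integral elements of $G(\mathbb Q_p)$ that are block upper triangular modulo $p^r$ with diagonal part in the image of $L_0$. We view $\mathbb B_r$ as a neighbourhood of the base point in $G/Q$.

An element $g\in G^c/N_B$ lying over the big cell $\overline N\subset G/Q$ has the form $z\,l\,N_B$ with $z\in\overline N$ and $l\in L^c$. Write $z(g)=z$, and let $a(g)\in A$ be the image of $l$.

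Let $V\subset\mathcal W$ be a point or a finite disjoint union of closed polydiscs, with universal character $\kappa$. Put

$$\mathbb A_c=\{a\in A^{\rm an}:|\chi(a)-1|\le|p|^c\text{ for all }\chi\in X^*(A_C)\}.$$

For $c\gg0$, the character $\kappa$ extends uniquely to an analytic character of $\mathbb A=A_0\mathbb A_c$, given on $\mathbb A_c$ by $\exp\circ\, d\kappa\circ\log$. It has absolute value one. Let $\mathbb T\subset T^{c,\rm an}$ be the preimage of $\mathbb A$.

Take $r$ so large that the points of $L^{\rm an}$ congruent to $1$ modulo $p^r$ map into $\mathbb A_c$. Block factorization shows that for $\gamma\in I_r$ and $z(g)\in\mathbb B_r$,

$$z(\gamma g)\in\mathbb B_r,\qquad a(\gamma g)\in a(\gamma)a(g)\mathbb A_c.\tag{6}$$

We use $z$ and $a$ on $Y_\infty$ through $\tilde\pi$. By (6), the open set

$$Y(r)=\{y:z(y)\in\mathbb B_r,\ a(y)\in\mathbb A\}$$

is $I_r$-stable. It therefore descends to an open subspace of $Y^{\rm an}_{K,C}$ for each $K\subset I_r$.

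### 4.2. Cuspidality

For dominant $\lambda$, let $v_\lambda$ be a highest weight vector in the irreducible representation of that weight. Give this representation a norm with an orthonormal basis of weight vectors, and put $|g|_\lambda=\|gv_\lambda\|$. Extend this to all $\lambda$ by taking quotients.

Up to bounded factors, $|g|_\lambda$ is independent of choices, multiplicative in $\lambda$, and invariant under left translation by a compact subset of $G(\mathbb Q_p)$. For a function $f$ of weight $\lambda$, put

$$\|f\|(y)=|f(y)|/|\tilde\pi(y)|_\lambda.$$

Call $f$ *cuspidal* if $\|f\|$ is bounded and, for each $\epsilon>0$, is at most $\epsilon$ outside the preimage of a quasi-compact subset of the open Shimura variety.

A bounded analytic function on the complement of a divisor in a smooth rigid space extends across it [Lü, Thm. 1.6]. The extension vanishes on the divisor exactly when the function tends to zero there. By (HT), $|\tilde\pi(y)|_\lambda$ is bounded above and below along any section $y$ of $\overline Y_K$ over an affinoid. Together with GAGA, this identifies the cuspidal functions of weight $\lambda$ on all of $Y_{K,C}^{\rm an}$ with the classical cusp forms.

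**Definition.** Let $S_{V,r}$ be the space of analytic functions $f$ on $Y(r)\times V$, at level $I_r$, that satisfy

$$f(y\tau)=\lambda_0(\tau)\kappa(\tau)f(y)\qquad(\tau\in\mathbb T)$$

and are cuspidal with respect to $|\cdot|_{\lambda_0}$. Give it the norm $\sup\|f\|$. Put $S^\dagger_\kappa=\varinjlim_r S_{\kappa,r}$.

The transformation rule shows that $S_{V,r}$ does not depend on the admissible choice of $c$. For $\chi\in X^*(A_C)$, the function $|\cdot|_\chi$ is bounded above and below on $Y(r)$. So replacing $(\lambda_0,\kappa)$ by $(\lambda_0+\chi,\kappa\chi^{-1})$ does not change the space.

### 4.3. Hecke operators

Prime-to-$p$ Hecke operators act continuously by (HT). For $\nu\in\Lambda^+$ and $t=\nu(p)$, put

$$(U_\nu f)(y)=\sum_{u\in N_0/tN_0t^{-1}}f(t^{-1}u^{-1}yt).\tag{7}$$

We have $z(t^{-1}yt)=t^{-1}z(y)t$ and $a(t^{-1}yt)=a(y)$. So $f(t^{-1}yt)$ is defined on $Y(r)$, and it is invariant under $\mathbb B_r(\mathbb Q_p)L_0\,tN_0t^{-1}$. Formula (7) is its trace from that group to $I_r$. Thus $U_\nu$ is a continuous endomorphism of $S_{V,r}$. The formula also gives $U_\nu U_{\nu'}=U_{\nu+\nu'}$.

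From now on, $t=\nu_0(p)$ and $U=U_{\nu_0}$. Since $t^{-1}\mathbb B_rt\subset\mathbb B_{r+1}$, the same formula defines a $\mathbf T$-linear map $U':S_{V,r+1}\to S_{V,r}$ with

$$U'\circ\mathrm{res}=U,\qquad \mathrm{res}\circ U'=U.\tag{8}$$

### 4.4. Classical forms

Let $\kappa=\chi\psi$ and $\lambda=\lambda_0+\chi$. The extension of $\psi$ to $\mathbb A$ is trivial on $\mathbb A_c$. By (6), $\psi\circ a$ is a character of $I_r$.

A classical cusp form $\Phi$ of weight $\lambda$ has *nebentypus $\psi$* if, for some large $r$,

$$\Phi(\gamma y)=\psi(a(\gamma))^{-1}\Phi(y)\qquad(\gamma\in I_r).$$

Then $\psi(a(y))\Phi(y)$ lies in $S_{\kappa,r}$. Under this map, $U_\nu$ corresponds to the usual double coset operator multiplied by $\lambda(\nu(p))$.

The map is injective. Indeed, by Lemma 3(2), the preimage of $\mathbb B_r$ meets every connected component of the flag space at every level.

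## 5. Projectivity and compactness

Recall that a Banach module has property (Pr) if it is a direct summand of a potentially orthonormalizable module [Bu].

**Proposition 4.** Let $V\subset\mathcal W$ be a finite disjoint union of closed polydiscs defined over a finite extension of $E$, and let $r\gg0$.

1. The $\mathcal O(V)$-module $S_{V,r}$ has property (Pr).
2. If $V'\subset V$ is a point or another such union, then $S_{V,r}\widehat\otimes_{\mathcal O(V)}\mathcal O(V')=S_{V',r}$.
3. The operator $U$ on $S_{V,r}$ is compact.

*Proof.* For a compact simple root $\alpha$ we have $\langle\delta,\alpha^\vee\rangle=-2$. So (R) implies $\langle\lambda_0-\delta,\alpha^\vee\rangle>0$ for all $\alpha\in\Delta_L$.

The sum $2\rho_N$ of the roots in $N$ belongs to $X^*(A_C)$, and is positive on $\alpha^\vee$ for $\alpha\in\Delta\setminus\Delta_L$. Add a multiple of $2\rho_N$ to $\lambda_0$ and translate $V$ accordingly. We may then assume that $\lambda_0-\delta$ is strictly dominant.

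We work at a sufficiently small level $K$, normal in $I_r$, and over a sufficiently large finite extension $E'/E$.

**Step 1: the tube.** Take a large multiple $\chi$ of $2\rho_N$. There is a section $s_0$ of $\mathcal O(\chi)$ whose non-vanishing locus is the preimage of $\overline N$. For $\chi$ large, the entries of $p^{-r}(z-1)s_0$ are global sections.

Adjoin to these a basis of $H^0(\mathcal O(\chi))$, multiplied by a large power of $p$. We obtain generating sections $s_0,\dots,s_l$ such that the preimage of $\mathbb B_r$ is $\{|s_i|\le|s_0|\text{ for all }i\}$. By Lemma 2, this locus descends to a quasi-compact open $\mathcal U_r\subset\widetilde F_{K,E'}^{\rm an}$.

**Step 2: the line bundle of weight $\kappa$.** Choose $c'\geq c$ such that $\kappa\equiv1\bmod p$ on $\mathbb A_{c'}\times V$.

The lattice $X^*(A_C)$ is saturated in $X^*(T^c)$, so $T^c\to A$ has a section over $E$. Let $y$ be a local section of the $T^c$-torsor over the tube. Apply Lemma 1 to the coordinates of $a(y)$, and translate $y$ by the inverse of the approximation. This arranges $a(y)\in\mathbb A_{c'}$ near any given point.

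By quasi-compactness, we get a finite affinoid cover $(W_i)$ of $\mathcal U_r$, with sections $y_i$ satisfying $a(y_i)\in\mathbb A_{c'}$. We may assume that $D$ is principal on each $W_i$.

Write $y_i=y_j\tau_{ij}$ on overlaps. The cocycle $\kappa(\tau_{ij})\in1+p\mathcal O^+$ defines a line bundle $\mathcal P$ on $\mathcal U_r\times V$. Over $W_i\setminus D$ we have $Y(r)=y_i\mathbb T$. Evaluating forms on the $y_i$ and extending across $D$ as in §4.2 gives an isomorphism of Banach modules

$$S_{V,r}=H^0\big((\mathcal U_r\times V)_C,\ \omega^{\lambda_0}(-D)\otimes\mathcal P\big)^{I_r/K}.\tag{9}$$

The same holds for $V'$, with the restriction of $\mathcal P$.

**Step 3: vanishing.** We claim that over $E'$,

$$H^i\big(\mathcal U_r\times V,\ \omega^{\lambda_0}(-D)\otimes\mathcal P\big)=0\qquad(i>0).\tag{10}$$

Put $\mathcal L_1=\omega^{\lambda_0-\delta}$. By (5), the sheaf in (10) is $\Omega^n\otimes\mathcal L_1\otimes\mathcal P$.

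By Lemma 3, $\mathcal L_1$ is big on each component. Kodaira's lemma and resolution of singularities give a projective birational map $\beta:X\to\widetilde F_{K,E'}$ with $X$ smooth, an ample bundle $\mathcal H_1$ on $X$, and a section $e$ of $\mathcal L_1^k\otimes\mathcal H_1^{-1}$ whose zero set has simple normal crossings. Since $R\beta_*\Omega^n_X=\Omega^n_{\widetilde F_K}$, it suffices to prove the corresponding vanishing on $\beta^{-1}(\mathcal U_r)\times V$.

Start with a flat projective model of $X$ on which a power of $\mathcal H_1$ extends to an ample bundle. This property survives admissible blow-ups and normalization. Replacing $(\mathcal H_1,e)$ by a power and using Lemma 2, we obtain a normal projective model $\mathfrak X$ such that:

* $\mathcal H_1$ extends to an ample bundle;
* $\mathcal L_1$ extends to a bundle that is globally generated on $\mathfrak X_0$;
* the sections of Step 1 define a morphism $\bar s:\mathfrak X_0\to\mathbb P^l$;
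* each $\beta^{-1}(W_i)$ is the tube of an open subset of $\mathfrak X_0$.

Let $\mathfrak U$ be the formal open subscheme $\{\bar s_0\ne0\}$. Its generic fibre is $\beta^{-1}(\mathcal U_r)$. Its special fibre is $\bar s^{-1}(\mathbb A^l)$, which is proper over $\mathbb A^l$.

Let $\mathfrak V$ be the standard smooth affine model of $V$; its canonical bundle is trivial. By normality, the cocycle of Step 2 extends $\mathcal P$ to $\mathfrak U\times\mathfrak V$. This extension is trivial on the special fibre.

Theorem B therefore applies to $\mathfrak U\times\mathfrak V$, with

$$\mathcal L=\mathcal L_1\otimes\mathcal P,\qquad\mathcal H=\mathcal H_1\otimes\mathcal P^k,$$

and the same section $e$. This proves (10).

**Step 4: projectivity and base change.** The alternating Čech complex for $(W_i\times V)$ is a bounded complex of potentially orthonormalizable modules. By (10) it is exact in positive degrees.

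A continuous surjection onto a module with property (Pr) splits. By descending induction, the augmented Čech complex is split exact. So its $H^0$ is a direct summand of its degree zero term, and commutes with completed base change.

Extend scalars to $C$ and take invariants under the finite group $I_r/K$. By (9), this proves (1) and (2).

**Step 5: compactness.** Choose $K$ suitable for both $r$ and $r+1$. The closure of $\mathcal U_{r+1}$ lies in $\mathcal U_r$, because the closure of $\mathbb B_{r+1}$ lies in $\mathbb B_r$.

Since $\widetilde F_K$ is proper, we may choose the cover of $\mathcal U_{r+1}$ so that each member is relatively compact in an affinoid of $\mathcal U_r$. Restriction of sections of a line bundle along such an inclusion, multiplied by $V$, is a compact map of $\mathcal O(V)$-modules.

By Step 4, $S_{V,r+1}$ is a direct summand of its degree zero Čech term. So $\mathrm{res}:S_{V,r}\to S_{V,r+1}$ is compact, and (8) proves (3). ∎

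## 6. Classicality

Let $\lambda$ be dominant and put $b=b(\lambda)$. If $Q=G$, the tube is the whole flag space and all forms are classical. So assume $Q\ne G$.

In an irreducible representation, let $\mathrm{pr}$ be the projection onto the highest $\nu_0$-weight space. Put

$$\sigma(g)=\|\mathrm{pr}(gv_\lambda)\|,\qquad\theta_\lambda(g)=\sigma(g)/|g|_\lambda\le1.$$

Then $\sigma(t^{-m}gt^m)=\sigma(g)$. Also $\theta_\lambda$ is bounded below over $\mathbb B_r$, since $\mathrm{pr}(zlv_\lambda)=lv_\lambda$. Below, $\ll$ means an inequality up to a constant independent of $m$ and of the point.

**Lemma 5.** Let $\mathbb B'$ be a neighbourhood of the base point of $G/Q$. If $m\geq 0$ and the image of $g$ lies outside $t^m\mathbb B'$, then $\theta_\lambda(g)\ll p^{-mb}$.

*Proof.* For $\alpha\in\Delta$, define $v_\alpha$ and $\theta_\alpha$ using the corresponding fundamental representation of the simply connected cover of $G^{\rm der}$. The representation of weight $\lambda$ embeds in a tensor product of these. Hence

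$$\theta_\lambda\ll\prod_\alpha\theta_\alpha^{\langle\lambda,\alpha^\vee\rangle}.$$

The vectors $v_\alpha$ with $\alpha\notin\Delta_L$ embed $G/Q$ in a product of projective spaces. So there is $c_0>0$ such that every $g'$ outside $\mathbb B'$ satisfies

$$\|(1-\mathrm{pr})g'v_\alpha\|\ge c_0\|\mathrm{pr}(g'v_\alpha)\|$$

for some $\alpha\notin\Delta_L$.

Every non-highest weight of that representation is obtained from the highest weight by subtracting $\alpha$ and possibly further positive roots. Therefore $\theta_\alpha(t^mg')\le c_0^{-1}p^{-m\langle\alpha,\nu_0\rangle}$. All other factors in the product are at most one. ∎

**Proposition 6.** Let $\kappa=\chi\psi$, with $\lambda=\lambda_0+\chi$ dominant, and let $h<b(\lambda)$. Every $f\in S_{\kappa,r}^{\le h}$ is classical.

*Proof.* Multiply forms by $\psi(a(y))^{-1}$. They then become sections of $\omega^\lambda$ over the preimage of $\mathbb B_r$ in $F_\infty$, with nebentypus $\psi$.

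Choose $h<h'<b$. The space $S_{\kappa,r}^{\le h}$ is finite dimensional, and $U$ is invertible on it. So $f_m=U^{-m}f$ has norm $\ll p^{mh'}$. Put $\epsilon_m=p^{-m(b-h')}$, which tends to zero.

For $u\in N_0/t^mN_0t^{-m}$, let $\Omega_{m,u}\subset|F_\infty|$ be the preimage of $ut^m\mathbb B_r\subset G/Q$. On this open set define

$$\phi_{m,u}(y)=f_m(t^{-m}u^{-1}yt^m).$$

The two properties of $\sigma$ and $\theta_\lambda$ noted before Lemma 5 give $|\phi_{m,u}(y)|\ll p^{mh'}\sigma(u^{-1}\tilde\pi(y))$. Since $N_0$ is compact, Lemma 5 shows that for each fixed $\mathbb B'$,

$$\|\phi_{m,u}\|\ll\epsilon_m\quad\text{at points of }\Omega_{m,u}\text{ not lying over }ut^m\mathbb B',\tag{11}$$

uniformly in $u\in N_0$.

Extend each $\phi_{m,u}$ by zero, as a function on points, and put $\Phi_m=\sum_u\phi_{m,u}$. This is a trace from $I_r\cap t^mI_rt^{-m}$ to $I_r$, so $\Phi_m$ has nebentypus $\psi$. It is bounded and tends to zero at infinity. Over $\mathbb B_r$ it equals $U^mf_m=f$.

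*The sequence $\Phi_m$ converges uniformly.* Since $f_m=Uf_{m+1}$, on $\Omega_{m,u}$ we have

$$\phi_{m,u}=\sum_{u'\mapsto u}\phi_{m+1,u'}.$$

So $\Phi_{m+1}-\Phi_m$ is a sum of terms $\phi_{m+1,u'}$ evaluated outside $\Omega_{m,u'}$. Apply (11) with $\mathbb B'=t^{-1}\mathbb B_r$. It gives $\|\Phi_{m+1}-\Phi_m\|\ll\epsilon_m$.

*Each $\Phi_m$ is locally close to an analytic section.* Fix representatives $u$. Let $\Omega'_{m,u}\subset\Omega_{m,u}$ be the preimage of the closure of $ut^m\mathbb B_{r+1}$; it is closed. Given a point $x$, put $J=\{u:x\in\Omega_{m,u}\}$. Then

$$\bigcap_{u\in J}\Omega_{m,u}\ \setminus\ \bigcup_{u\notin J}\Omega'_{m,u}$$

is an open neighbourhood of $x$. On it, $\sum_{u\in J}\phi_{m,u}$ is analytic. By (11), this sum differs from $\Phi_m$ by $\ll\epsilon_m$.

These local sections therefore glue modulo arbitrarily high powers of $p$, compatibly as $m$ varies. Since $\widehat{\mathcal O}^+=\varprojlim\mathcal O^+/p^j$, they define a section $\Phi$ of $\omega^\lambda\otimes\widehat{\mathcal O}$ on $F_\infty$ with values $\lim\Phi_m$.

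The section $\Phi$ has nebentypus $\psi$, so it descends along the pro-étale tower to a finite level. On a smooth rigid space over $C$, sections of $\widehat{\mathcal O}$ are analytic functions [S2, Prop. 3.23]. So $\Phi$ is analytic.

Finally, $\Phi$ is a uniform limit of the $\Phi_m$, so it is cuspidal. By §4.2 it is a classical cusp form, and it restricts to $f$. ∎

## 7. Proof of Theorem A

We use the eigenvariety machine [Bu, Construction 5.7, Lemmas 5.8–5.9], [Ch, §6.4]. Its input is a system of (Pr) modules over the affinoids of $\mathcal W$, with a commutative algebra of operators containing a compact operator. The modules must be compatible with base change up to *links*, which are composites of pairs of maps as in (8). Its output is a rigid space, locally finite over $\mathcal W$, whose fibres are the finite slope eigensystems and which has the properties in (1).

Exhaust $\mathcal W$ by finite unions of closed polydiscs. Proposition 4 and (8) supply the input. By (8), the finite slope part of $S_{\kappa,r}$ is independent of large $r$. This proves (1) and (2). Part (3) was proved in §4.4, and part (4) is Proposition 6.

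For (5), let $x\in\mathcal E$ have locally algebraic weight $\kappa_0$. By construction, $x$ has a basis of affinoid neighbourhoods $\mathcal E'$ that are finite over a polydisc $V'\ni\kappa_0$, with every irreducible component surjecting onto $V'$. The function $U$ is a unit on $\mathcal E'$, so slopes on $\mathcal E'$ are bounded by some $h$.

For a sufficiently divisible integer $m\geq1$, the weights $\kappa_0\chi$ with $\chi\in mX^*(A_C)$ lie in $V'$. They are Zariski dense there: in the local coordinate $d\kappa$, they are $p$-adically dense in a translate of a $\mathbb Z_p$-lattice that spans the tangent space.

Replace $\chi$ by $\chi+mp^j\cdot2\rho_N$. As $j\to\infty$, these weights converge to $\kappa_0\chi$, and they eventually satisfy the hypotheses of (4). So the weights to which (4) applies with the bound $h$ are Zariski dense in $V'$. Their preimages are classical points, and are Zariski dense in $\mathcal E'$. This proves accumulation at $x$.

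Every component of $\mathcal W$ contains a character of finite order. By the argument above, locally algebraic weights are Zariski dense in $\mathcal W$. By (1), every irreducible component of $\mathcal E$ then contains a point of locally algebraic weight. Accumulation at these points shows that the classical points are Zariski dense in $\mathcal E$. ∎
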